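# Gromov–Witten invariants detect the nefness of the canonical bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that nefness of the canonical bundle of a compact Kähler manifold is a symplectic deformation invariant in every dimension. This was known up to dimension three. The main step is that every birational Mori contraction of a manifold contracts a class with a nonzero Gromov–Witten invariant. We deduce this from a positivity theorem, proved by taking a limit of equivariant volumes of jet spaces.

## 1. Introduction

Two compact Kähler manifolds are *symplectically equivalent* if a diffeomorphism identifies the symplectic deformation classes of their Kähler forms. Such a diffeomorphism preserves $c_1$ and the Gromov–Witten invariants.

**Previous results.** Ruan [R1] proved that nefness of $K_X$ is invariant under symplectic equivalence for projective surfaces and threefolds. Lin [L] extended this to Kähler threefolds. Both proofs use the classification of extremal rays. In all dimensions, Kollár [K] and Ruan [R2] proved that uniruledness is invariant, which handles contractions of fibre type. Special extremal rays in higher dimension were studied by Wiśniewski [W2] and Tian [T].

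For holomorphic families, invariance of nefness is due to Wiśniewski [W1] for projective morphisms and to Li–Liu–Rao [LLR] for Kähler morphisms. To my knowledge, the symplectic statement was open in every dimension $\ge4$.

**New results.**

**Theorem A.** *Let $X$ be a compact Kähler manifold of any dimension. Then $K_X$ is nef if and only if all genus zero Gromov–Witten invariants in classes $\beta$ with $K_X\cdot\beta<0$ vanish. In particular, nefness of the canonical bundle is invariant under symplectic equivalence.*

**Theorem B.** *Let $\varphi:X\to Y$ be a projective bimeromorphic morphism from a compact Kähler manifold onto a normal Kähler space. Suppose that $-K_X$ is $\varphi$-ample and $\varphi$ is not an isomorphism. Then some three-point genus zero invariant in a class $\beta\neq0$ with $\varphi_*\beta=0$ is nonzero.*

Both follow from a local statement. Let $\varphi:X\to Y$ be a projective birational morphism from a smooth $n$-dimensional variety onto a normal affine variety, with $H=-K_X$ ample. Let $X_0$ be a fibre of dimension $\nu\ge1$, and let $F\subset X_0$ be a component of dimension $\nu$. Define classes in $H_*(X_0)$ by
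$$J_0=[F],\qquad J_d=\sum_{H\cdot\beta=d}\mathrm{ev}_{2*}\frac{\mathrm{ev}_1^{*}[F]\cap[\overline M_{0,2}(X,\beta)]^{\rm vir}}{-1-\psi_2}.$$
Here $[F]$ is pulled back as a class with support in $F$. Let $\widehat\Gamma_X=\prod\Gamma(1+v)$, where $v$ runs over the Chern roots of $T_X$.

**Theorem C.** *The series*
$$\mathcal Z_F(\tau)=\sum_{d\ge0}e^{-d\tau}\int_{J_d}e^{\tau H}\,\widehat\Gamma_X$$
*converges for all real $\tau$, and its sum is nonnegative and nondecreasing.*

The term $d=0$ is a polynomial of degree $\nu\ge 1$. It cannot be nonnegative and nondecreasing on all of $\mathbb R$, so there must be quantum corrections.

**Sources of ideas.** The logarithmic growth of the influence of $K_X$ on jet spaces is due to Demailly [De]. Jets were recently used to construct rational curves in [DG]. The interpretation of the $J$-function and of $\widehat\Gamma_X$ through spaces of discs comes from Givental [Gi] and Galkin–Golyshev–Iritani [GGI]. Section 3 adapts Drinfeld's model of arc spaces [Dr], and Step 3 of Section 4 is a variant of Elkik's approximation lemma [E].

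**Results used.** We use the standard properties of genus zero virtual classes: locality, compatibility with families, agreement of the algebraic and symplectic versions [Si], the product formula [B], and virtual localization [GP]. We also use the following theorems.

* (Briançon–Skoda, [LS].) If $r$ is integral over an ideal $\mathfrak a$ of a two-dimensional regular local ring, then $r^{k+1}\in\mathfrak a^k$.
* (Popescu, [P].) The ring $\mathbb C\{y\}$ of convergent power series in $y=(y_1,\dots,y_k)$ is a filtered colimit of smooth $\mathbb C[y]$-algebras.
* (Hacon–Xie, [HX, Theorem 1.4 and the remark after it].) If $\omega$ is a Kähler class and $K_X+\omega$ is nef, then $K_X+\omega$ is the pullback of a Kähler class by a projective contraction $\varphi:X\to Y$ with $-K_X$ $\varphi$-ample.

The preprint [HX] is needed only for Theorem A when $X$ is not projective.

Sections 2–6 take place in the setting of Theorem C.

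## 2. Volumes of jet spaces

### Conventions

Let $Z$ be an analytic cycle invariant under a holomorphic circle action. After inverting the equivariant parameter, its equivariant Borel–Moore class comes from a unique class on the fixed locus. We set the parameter equal to $1$ and call the result $\operatorname{loc}(Z)$.

This class depends only on the germ of $Z$ along the fixed locus. It commutes with proper pushforward and with specialization. Pullback by a submersion that identifies the fixed loci divides it by the Euler class of the relative tangent bundle. A line bundle $L$ of weight $a$ has Euler class $a+c_1(L)$.

The letter $C$ denotes varying constants that never depend on the integers $b,d$ below.

### The anticanonical cone

Embed $\widehat X=\operatorname{Spec}\bigoplus_{k\ge0}H^0(X,H^k)$ in $\mathbb A=\mathbb C^N$ by homogeneous generators of weights $w_i\ge0$. We choose those of weight zero to vanish on $X_0$. Let $I$ be the ideal of $\widehat X$, and let $c=N-n-1$.

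Let $O\subset\mathbb A$ be the subspace where the coordinates of positive weight vanish. Then $\widehat X^*=\widehat X\setminus O$ is a principal $\mathbb C^*$-bundle over $X$. Write $\widehat F$ for its restriction to $F$. Its tangent bundle descends to a bundle $\widehat T$ on $X$, an extension of $T_X$ by $\mathcal O$. Let $\mathsf e_a$ be the Euler class of $\widehat T$ with weight $a$.

The total space $\widetilde X$ of $K_X$ maps properly and birationally onto $\widehat X$. Let $\Sigma\subset\widehat X\cap O$ be the set of points lying over the image of the exceptional locus of $\varphi$. Then $\widetilde X\to\widehat X$ is an isomorphism over $\widehat X\setminus\Sigma$. The manifold $\widetilde X$ has a nowhere vanishing holomorphic volume form $\Omega$ of weight $1$.

Fix a large, sufficiently divisible integer $\gamma$. Choose finite-dimensional spaces $\mathcal I\subset I$ and $\mathcal P\subset\mathbb C[\mathbb A]$ of polynomials of weight $\gamma$ such that:

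* $\mathcal I$ defines $\widehat X^*$ scheme-theoretically in $\mathbb A\setminus O$;
* $d\mathcal P$ spans every cotangent space of $\widehat X^*$.

Put $\kappa=N\gamma-\sum w_i$. We may assume $w_i\le\gamma\le\kappa$ and $(n+1)\gamma\le2\kappa$.

### Jets

Let $Z_b\subset(\mathbb C[t]/t^{b+1})^N$ be the closure of the set of $b$-jets $s$ of $\widehat X$ with $s(0)\in\widehat F$. It has dimension $(n+1)b+\nu+1$. It is a component of the zero set of at most $Cb$ equations of bounded degree, so $\deg Z_b\le C^b$.

Give the coefficient $s_{i,j}$ of $t^j$ in $s_i$ the weight $w_i\zeta+j$. The coordinates with $w_i=j=0$ vanish on $Z_b$, and we omit them. Degenerating $Z_b$ to coordinate subspaces shows that its equivariant multiplicity is
$$v_b(\zeta)=\sum_S\frac{m_S}{\prod_{(i,j)\in S}(w_i\zeta+j)},\qquad m_S\ge0,\quad\sum_S m_S\le C^b. \tag{1}$$
Let $V_b(T)$ be the sum of the residues of $e^{T\zeta}v_b(\zeta)$.

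Each term of (1) is the Laplace transform of a positive measure. Hence $V_b(T)\ge0$ for $T>0$. The same argument applies to the effective divisor cut on $Z_b$ by a coordinate $s_{i,0}$ of positive weight. Its equivariant multiplicity is $w_i\zeta v_b$, so $V_b'(T)\ge0$ for $T>0$.

Localize on the quotient by $\mathbb C^*$ of the set of jets not contained in $O$. The pole at $\zeta=-d$ comes from the points of $Z_b$ of the form $t^d\cdot p=(t^{w_id}p_i)_i$ with $p\notin O$. If $\gamma d\le b$, the equations $\mathcal I$ force $p\in\widehat X^*|_{X_0}$. As $p$ has trivial stabilizer, $d$ is then an integer, and
$$\operatorname{Res}_{\zeta=-d}e^{T\zeta}v_b(\zeta)=e^{-dT}\int_{\operatorname{loc}_d(Z_b)}e^{TH}. \tag{2}$$
Here $\operatorname{loc}_d(Z_b)\in H_*(X_0)$ is computed with $s_{i,j}$ of weight $j-w_id$.

**Proposition 1.** *There is a constant $C_1$ such that, for $d\ge1$ and $b\ge C_1d$, the class*
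$$I_{d,b}=b^{-d}\,\mathsf e_1\cdots\mathsf e_b\cap\operatorname{loc}_d(Z_b)$$
*has norm at most $(C/d)^d$. For fixed $d$,*
$$\lim_{b\to\infty}I_{d,b}=I_d:=\sum_{k=0}^d\frac{(-1)^k}{k!}J_{d-k}.$$

For $d=0$ we have $I_{0,b}=[F]$, because the jets of a manifold form a tower of affine bundles.

**Proof of Theorem C, assuming Proposition 1.** Choose $A\in\frac1{2\gamma}+\frac1\gamma\mathbb Z$ between $b/(2C_1)$ and $b/C_1$. The poles to the left of $-A$ lie inside the rectangle $[-b-1,-A]+i[-1,1]$.

On its boundary, the numbers $|w_i\zeta+j|$ are at least $1/(2\gamma)$, and at most $C$ of them lie in any unit interval. Each denominator in (1) therefore has modulus at least $C^{-b}(b!)^{n+1}$. So these poles contribute at most $C^be^{-AT}$ to $(b!)^{n+1}V_b(T)$. For $T=\log b+\tau$, this tends to zero.

Gauss's product formula gives $(b!)^{n+1}b^H/(\mathsf e_1\cdots\mathsf e_b)\to\widehat\Gamma_X$. By (2), Proposition 1 and dominated convergence,
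$$\lim_{b\to\infty}(b!)^{n+1}V_b(\log b+\tau)=\sum_de^{-d\tau}\int_{I_d}e^{\tau H}\widehat\Gamma_X=\exp(-e^{-\tau})\,\mathcal Z_F(\tau).$$
The series $\mathcal Z_F$ converges because $\sum J_dz^d=e^z\sum I_dz^d$ is entire. Thus $\exp(-e^{-\tau})\mathcal Z_F$ is nonnegative and nondecreasing.

Now $\mathcal Z_F(\tau)=\int_FL(-\tau H)\widehat\Gamma_X$, where $L$ is the standard fundamental solution of the small quantum connection, restricted to contracted classes. It may be computed on a projective compactification of $\varphi$ with smooth source. By the product formula, $\mathcal Z_{F^k}=\mathcal Z_F^k$ for the morphism $X^k\to Y^k$. Applying the previous paragraph to this morphism shows that $\exp(-e^{-\tau}/k)\mathcal Z_F$ is nondecreasing. Let $k\to\infty$. ∎

## 3. A finite-dimensional model

Fix $d\ge1$ and $b\ge C_1d$, with $C_1$ large. Put
$$\delta=\kappa d,\qquad d'=3\delta-\gamma d.$$
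Let $\mathscr O$ be the Banach algebra of functions continuous on the closed unit disc $\Delta$ and holomorphic inside.

An element $\Phi=(x,f)$ of $\Lambda=\mathcal P^{n+1}\times\mathcal I^c$ is a map $\mathbb A\to\mathbb C^{n+1}\times\mathbb C^c$. Its Jacobian $Q=\det\Phi'$ has weight $\kappa$. We work in a small invariant neighbourhood, in $\mathscr O^N\times\Lambda$, of
$$\widehat B=\{(t^d\cdot p,\Phi):p\in\widehat X^*|_{X_0},\ Q(p)\ne0\}.$$
We usually omit $\Phi$ from the notation. Near such a point $p$, the functions $f$ are local equations of $\widehat X$.

The torus $\mathbf T=\mathbb C^*\times(\mathbb C^*)^N$ acts freely, through the weights on $\mathbb A$ and by scaling the components of $\Phi$. *We count dimensions before dividing by $\mathbf T$, and compute localized classes after dividing.* The space $B=\widehat B/\mathbf T$ is independent of $d$. It is an affine bundle over a product of flag bundles over $X_0$. Hence $H_*(X_0)$ injects into $H_*^{BM}(B)$, and we may prove Proposition 1 there.

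For a disc $s$ in our neighbourhood, write $Q(s)=q\cdot(\text{unit})$, with $q$ a monic polynomial of degree $\delta$. By division,
$$\Phi(s)=\sigma+tq^3h,\qquad\deg\sigma\le3\delta .$$
Call $h=(h_x,h_f)$ the *tail* of $s$. Let $W$ be the set of discs with zero tail.

**Lemma 2.** *Near $\widehat B$ there is an equivariant isomorphism $s\mapsto(w,h)$ with $W\times\mathscr O^N$, such that $w\equiv s\bmod tq^2$ and $\Phi(w)=\sigma$. The space $W$ is a manifold of dimension $\dim\Lambda+(3N-1)\delta+N$. It is an open subset of an algebraic set defined by equations of degree at most $C$ in at most $Cd$ variables.*

*Proof.* For small $y\in\mathscr O^N$, consider the equation
$$\Phi(s+tq^2y')=\Phi(s)+tq^2\Phi'(s)y .$$
The nonlinear terms on the left are divisible by $t^2q^4$, and $q\,\Phi'(s)^{-1}$ has entries in $\mathscr O$. So the equation has the form $y'+O(y'^2)=y$, and it has a unique small solution. Replacing $s$ by $s+tq^2y'$ does not change $q$. Every small tail can be added or removed in this way, which gives the isomorphism.

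Along $\widehat B$, the tails account exactly for the weights $>d'$. So $W$ has dimension $\dim\Lambda+\sum_i(d'+w_id+1)$, as stated.

Let $\bar s$ be the remainder of $w$ modulo $tq^2$. There are polynomials $\alpha,y$ of degree at most $Cd$ with
$$Q(\bar s)=q\alpha,\qquad\operatorname{adj}(\Phi'(\bar s))\,(\sigma-\Phi(\bar s))=tq^3y. \tag{3}$$
Conversely, the first paragraph recovers a unique $w$ from any solution of (3) near $\widehat B$. These equations have bounded degree in the coefficients of $\Phi,q,\bar s,\sigma,\alpha,y$. ∎

The coefficients of $\Phi,\bar s,\sigma$ embed $W$ near $\widehat B$, as one checks on tangent spaces. Let $W_F\subset W$ be defined by $w(0)\in\widehat F\cup\{0\}$. Evaluation at $0$ is a submersion, so $W_F$ has pure dimension
$$M=\dim\Lambda+(3N-1)\delta+\nu+1,$$
and $q(0)\ne0$ on a dense subset.

Let $\mathsf E$ be the space of $c$-tuples $\eta$ of polynomials of degree $<3\delta$. Define $\mathcal G_b\subset W_F\times\mathsf E\times\mathbb C$ as the closure of
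$$\{(w,\eta,\lambda):\ \lambda q(0)\ne0,\quad f(w)\equiv\lambda t^{b+1}\eta\bmod tq^3\}.$$
It is invariant if $\lambda$ has weight $0$ and $\eta_j$ has weight $b+1+j-\gamma d$. These weights lie in $[b/2,2b]$. Let $\mathcal C_b$ be the cycle $\lambda=0$ of $\mathcal G_b$.

**Lemma 3.** *We have*
$$\operatorname{loc}_d(Z_b)=\frac{\prod_i\prod_{a=b-w_id+1}^{b+d'}(a+w_iH)}{\prod_{a=d'+1}^{b+d'}\mathsf e_a}\cap\operatorname{loc}(\mathcal C_b).$$

*Proof.* The discs whose $b$-jet lies in $Z_b$ form the closure of the set where $s(0)\in\widehat F$, $q(0)\ne0$ and $t^{b+1}\mid f(s)$. The last condition says that $f(w)+tq^3(h_f\bmod t^b)=t^{b+1}\eta$ for some $\eta\in\mathsf E$.

This space of discs is therefore the product of three factors:

* the fibre $\lambda=1$ of $\mathcal G_b$;
* the tails $h_x$, which give one copy of $\widehat T$ in each weight $>d'$;
* the tails $h_f\in t^b\mathscr O^c$, which give one copy of $(\bigoplus H^{w_i})/\widehat T$ in each weight $>b+d'$.

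It is also $Z_b\times t^{b+1}\mathscr O^N$. Here the second factor gives one copy of $H^{w_i}$ in each weight $>b-w_id$.

Set to zero all tail coefficients of sufficiently large weight, so that both descriptions become finite-dimensional. Compare the two localized classes, and specialize $\lambda$ from $1$ to $0$. ∎

The cycle $\mathcal C_b$ lies over $\mathcal D=\{w\in W_F:f(w)=0\}$. A disc $w\in\mathcal D$ lies in $\widehat X$ near $\partial\Delta$, hence everywhere. Its lift $\widetilde w:\Delta\to\widetilde X$ meets the zero section with total multiplicity $d$. Let $m(w)$ be the part of this multiplicity that occurs at points mapped to $\Sigma$. Put
$$M_0=\dim\Lambda+(n+1)d'+d+\nu+1,\qquad c_0=M-M_0 .$$

**Lemma 4.** *An analytic family in $\mathcal D$ whose general member has $m(w)=m$ has dimension at most $M_0-m$. The closure $\mathcal D_0$ of the locus $m=0$ has pure dimension $M_0$, and the scheme $f(w)=0$ in $W_F$ is generically smooth along it.*

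*Proof.* Fix $\Phi$. Discs in the manifold $\widetilde X$ are unobstructed. The linearization of the condition $\deg x(\widetilde w)\le3\delta$ defines
$$\mathsf K=\{\xi\in\Gamma(\Delta,\widetilde w^*T\widetilde X):\deg dx(\xi)\le3\delta\}.$$
The function $dx_0\wedge\dots\wedge dx_n/\Omega$ has weight $(n+1)\gamma-1$. So it has $\delta_x=((n+1)\gamma-1)d$ zeros along $\widetilde w$, and $\delta_x+d\le3\delta$.

Division by its Weierstrass polynomial shows that the condition is transversal, and that
$$\dim\mathsf K=(n+1)(3\delta+1)-\delta_x=(n+1)(d'+1)+d.$$
It also shows that $\mathsf K$ surjects onto the sections of $\widetilde w^*T\widetilde X$ over any divisor of degree at most $d+1$. The following conditions are therefore independent.

* That $\widetilde w(0)$ lies over $X_0$ imposes at least $n-\nu$ conditions.
* Contact of order $\mu$ with the zero section at $0$ imposes $\mu$ more.
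* Contact of order $\mu$ at a moving point over the exceptional locus imposes at least $(\mu-1)+1$.

This proves the dimension bound. If $m=0$, then $w$ lies in the smooth locus of $\widehat X$, and the only condition is $w(0)\in\widehat F$. The same computation gives the dimension and the Zariski tangent space there. ∎

In particular, over a general point of $\mathcal D_0$, the cycle $\mathcal C_b$ is a vector space of dimension $c_0$ with multiplicity one. It is the normal space of $\mathcal D_0$, transformed by the unit $t^{-b}$ modulo $q^3$.

## 4. A uniform degree bound

A direct Bézout bound for $\mathcal C_b$ would lose a factor $b$ for every root of $q$. We show that only $m$ of the roots matter, and only through their ratios.

Let $\mathcal C_b^{(m)}$ be the part of $\mathcal C_b$ on whose components $m(w)=m$ generically. Put $N_0=1$, and $N_m=\max_{1\le g\le m}b^{g-1}/g!$ for $m\ge1$.

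**Lemma 5.** *Let $\pi:W\times\mathsf E\to\mathbb C^M$ be a polynomial map of bounded degree in $\Phi,\bar s,\sigma,\eta$. A general fibre of $\pi$ on $\mathcal C_b^{(m)}$ has at most $C^dN_m$ points, counted with multiplicity.*

### Step 1: sheets

Take finitely many points of the fibre over a general value $a_0$. Near each of them, $(\pi,\lambda):\mathcal G_b\to\mathbb C^M\times\mathbb C$ is finite and unramified off $\lambda=0$. Its degree is the multiplicity of the point.

Put $\lambda=\varpi^v$, with $v$ sufficiently divisible. We obtain distinct holomorphic maps $(w,\eta)(a,\varpi)$, defined on a neighbourhood $U$ of $(a_0,0)$, with $\pi(w,\eta)=a$. Call them *sheets*. We must bound their number. We may assume that the roots of $q$ are holomorphic on $U$. We shall freely shrink $U$ and move $a_0$ slightly.

For each sheet, Lemma 2 gives a family of discs $s$, equal to $w$ when $\varpi=0$, with
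$$f(s)=\Pi\eta,\qquad\Pi=\lambda t^{b+1}.$$
For every $\phi\in I$, the function $\phi(s)$ is divisible by $\Pi$. Indeed, $f$ generates $I$ at $s(0)$ for general parameters, which gives the factor $t^{b+1}$. It also generates $I$ along $s(\partial\Delta)$, which gives the factor $\lambda$.

### Step 2: choosing few roots

Let $\mathfrak j\subset\mathbb C[\mathbb A]$ be the ideal of $\Sigma$. It contains the coordinates of positive weight. Consider the discrete valuation ring of the divisor $\varpi=0$, and a complete algebraically closed valued field containing it.

Around each root of $q|_{\varpi=0}$, expand $s$ as a power series on the corresponding non-archimedean open unit disc. Call this residue disc *singular* if the root is mapped to $\Sigma$.

*Claim.* There are $g\le m$ distinct roots $\rho_1,\dots,\rho_g$ of $q$, and a polynomial $r=\prod(t-\rho_i)^{m_i}$ of degree at most $\delta$, such that
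$$|r|\le\max(|\mathfrak j(s)|,|\Pi|) \tag{4}$$
at every point of these residue discs.

On a nonsingular residue disc, $|\mathfrak j(s)|=1$ and there is nothing to prove. Let $D$ be an open disc inside a singular one. Write $|\cdot|_D$ for the supremum norm, and put
$$\|s\|_D=\max_{w_i>0}|s_i|_D^{1/w_i}.$$
Let $\mu(D)$ be the left derivative of $\log\|s\|_D$ with respect to the logarithm of the radius.

Then $\gamma\mu(D)$ is the number of zeros in $D$ of a general linear combination of the $s_i^{\gamma/w_i}$. Hence $\mu$ is monotone, and its sum over disjoint discs is at most $m$.

Call $D$ *active* if $\mu(D)>0$ and $\|s\|_D^\gamma>|\Pi|_D$. The second inequality is automatic when $0\in D$, since $\|s\|_D\ge(\operatorname{radius}D)^d$ and $b\ge\gamma d$. If $0\notin D$, then $|\Pi|$ is constant on $D$. It follows that a disc containing an active disc is active. The singular residue discs themselves are active.

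If $D$ is active, then $\mu(D)$ is an integer. To see this, evaluate $s$ at a general point of a slightly smaller circle, rescale to norm $1$, and reduce modulo the maximal ideal. Since $|\mathcal I(s)|\le|\Pi|<\|s\|^\gamma$, we obtain a point of $\widehat X^*$. The weights of its nonzero coordinates have greatest common divisor $1$. For each such coordinate of positive weight, $w_i\mu(D)$ is the number of zeros of $s_i$ in $D$. So $\mu(D)\in\mathbb Z$.

Consequently there are at most $m$ pairwise disjoint active discs. Consider the nonempty sets of roots of $q$ cut out by active discs. Any two are nested or disjoint. Choose one root $\rho_i$ in each minimal set.

Replace each root of $q$ in a singular residue disc by a chosen root in the smallest such set containing it. Discard the other roots, and call the resulting polynomial $r$. Every active disc contains at least as many roots of $r$ as of $q$. Integrating the number of roots with respect to the logarithm of the radius gives
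$$|r|_D\le|q|_D\le\|s\|_D^{\kappa}\le\|s\|_D^\gamma\qquad(D\text{ active}).$$

Given a point $z$, shrink a disc centred at $z$ for as long as it stays active. If it shrinks to $z$, or stops because $\mu$ becomes zero, then $\|s\|_D$ tends to $\|s(z)\|$. Otherwise $\|s\|_D^\gamma$ tends to $|\Pi(z)|$. This proves (4).

By the valuative criterion, $r$ is integral over $\mathfrak a=(\mathfrak j(s),\Pi)$ in the two-dimensional completed local rings at the roots. By Briançon–Skoda, $r^{k+1}\in\mathfrak a^k$ there. Since $q\in\mathfrak a$, this membership can be tested in the finite $\mathcal O_U$-module $\mathcal O_U[t]/q^k$. So for any fixed $k$, after moving $a_0$,
$$r^{k+1}\in\mathfrak a^k\quad\text{on }U\times\Delta. \tag{5}$$

### Step 3: changing $t^b$ away from the chosen roots

Regard $\Pi$ for a moment as a variable, and let $\mathcal R=\mathbb C[\mathbb A][\Pi,I/\Pi]$. By Step 1, a sheet defines a map $U\times\Delta\to\operatorname{Spec}\mathcal R$.

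Let $\chi$ be one of finitely many generators of $\mathfrak j$. The variety $\widehat X\setminus\{\chi=0\}$ is smooth and affine, so its conormal sequence splits. Clearing denominators gives an integer $l$ and a derivation $\xi_\chi:\mathbb C[\mathbb A]\to I$ with
$$\xi_\chi\phi\equiv\chi^l\phi\bmod I^2\qquad(\phi\in I).$$
The derivation $\Pi^{-1}\xi_\chi+\chi^l\partial_\Pi$ preserves $\mathcal R$, because it sends $\phi/\Pi$ to $(\xi_\chi\phi-\chi^l\phi)/\Pi^2$. It sends $\Pi$ to $\chi^l$. The derivation $\Pi\partial_\Pi$ also preserves $\mathcal R$.

By (5), there is an integer $K$, independent of $b$ and $d$, such that $r^K$ is a linear combination of $\Pi$ and the $\chi^l(s)$. Take the same combination of these derivations. It is a vector field on $\operatorname{Spec}\mathcal R$ with parameters in $U\times\Delta$.

Its flow for time $\epsilon$ changes $s$ and $\eta$ by multiples of $\epsilon$, and changes $\Pi$ to $\Pi+\epsilon r^K+O(\epsilon^2)$. For $\epsilon=\lambda tr^K\theta_1$, the new value of $\Pi$ is
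$$\Pi+\lambda tR\,(\theta_1+O(\lambda)),\qquad R=r^{2K}.$$
Let $\theta$ range over a large ball of polynomials of degree $<3\delta$. For small $\varpi$, solve $\theta_1+O(\lambda)=\theta$.

We obtain discs $s_\theta\equiv s\bmod\lambda tr$. Thus $s_\theta(0)=s(0)$, and the $\rho_i$ are still roots of the new polynomial $q_\theta$. Pass to the components in $W$, and reduce $\eta$ modulo $q_\theta^3$. This gives $(w_\theta,\eta_\theta)\in W_F\times\mathsf E$ with
$$f(w_\theta)\equiv\lambda t\,(t^b+R\theta)\,\eta_\theta\bmod tq_\theta^3. \tag{6}$$
This pair equals $(w,\eta)$ when $\theta=0$ or $\varpi=0$. After reparametrizing $a$, we may assume $\pi(w_\theta,\eta_\theta)=a$.

### Step 4: Bézout's theorem

Each sheet with $g$ chosen roots gives $g!$ *ordered sheets*. Fix $g$ and the ordered multiplicities $(m_1,\dots,m_g)$. There are at most $2^\delta$ choices.

Put $\ell=\deg R\le2K\delta\le b$, and write $\rho_i=\rho_1u_i$. The function $\rho_1$ is not identically zero, because $q(0)$ is not. If $g=0$, put $\rho_1=1$.

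Divide $t^b=P+RA$, with $\deg P<\ell$. The coefficient of $t^j$ in $P$ is homogeneous of degree $b-j$ in the $\rho_i$. So $P=\rho_1^{b-\ell}\widetilde P$, where $\widetilde P$ has degree at most $\ell$ in $\rho_1$ and at most $b$ in $u=(u_2,\dots,u_g)$. Introduce new parameters $\widetilde\theta,\widetilde\lambda$ by
$$\theta=-(A\bmod q_\theta^3)+\rho_1^{b-\ell}\widetilde\theta,\qquad\widetilde\lambda=\varpi^v\rho_1^{b-\ell}. \tag{7}$$
By (6), we obtain solutions of the system
$$w\in W_F,\quad q(\rho_i)=0,\quad\pi(w,\eta)=a,\quad f(w)-\widetilde\lambda\,t(\widetilde P+R\widetilde\theta)\eta=tq^3h. \tag{8}$$

The unknowns are $\rho_1$, $u$, and at most $Cd$ further variables: those of (3) and the coefficients of $\eta$ and $h$. The equations have degree at most $Cd$ in $\rho_1$, at most $b$ in $u$, and at most $C$ in the others. By the multihomogeneous Bézout theorem, (8) has at most $C^db^{g-1}$ isolated solutions. For $g=0$ the bound is $C^d$.

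Choose $(a,\widetilde\theta,\widetilde\lambda)$ general and close to $(a_0,0,0)$, and consider one ordered sheet. The right side of the first equation in (7) is independent of $\theta$ when $\varpi=0$. So that equation determines $\theta$ as a holomorphic function of $\varpi$, provided the ball in Step 3 is large enough. The second equation then has at least $v$ small solutions $\varpi$.

By generality, the resulting points $(a,\theta,\varpi)$ avoid any prescribed proper analytic subset. We may therefore assume that different ordered sheets take different values at them. We may also assume that $t^b+R\theta$ is coprime to $q_\theta$.

Where coprimality holds, $\eta$ and $h$ are determined by $(w,\rho,\widetilde\theta,\widetilde\lambda)$. These data vary in a space of the same dimension as $(a,\widetilde\theta,\widetilde\lambda)$. Hence our solutions of (8) are isolated.

A solution determines $\theta$ and $\varpi^v$ through (7). So it arises from at most $v$ pairs consisting of an ordered sheet and a value of $\varpi$. The number of ordered sheets is therefore at most the Bézout bound. Dividing by $g!$ and summing over the choices proves Lemma 5. ∎

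## 5. Comparison with stable maps

**Lemma 6.** *We have $\mathsf e_1\cdots\mathsf e_{d'}\cap\operatorname{loc}(\mathcal D_0)=I_d$.*

*Proof.* For $0\le j\le d$, consider the discs $s:\Delta\to\widehat X^*$ near the points $t^j\cdot p$, with $s(0)\in\widehat F$ and $\deg x(s)\le\gamma j+d'$. Let $\mathcal Q_j$ be the closure of this set.

A general point of $\mathcal D_0$ is uniquely of the form $\upsilon\cdot s$, with $\upsilon$ a monic polynomial of some degree $k$ and $s\in\mathcal Q_{d-k}$. This gives a proper bimeromorphic map onto $\mathcal D_0$. The coefficients of $\upsilon$ have weights $-1,\dots,-k$. Hence
$$\operatorname{loc}(\mathcal D_0)=\sum_k\frac{(-1)^k}{k!}\operatorname{loc}(\mathcal Q_{d-k}).$$
It remains to prove
$$\mathsf e_1\cdots\mathsf e_{d'}\cap\operatorname{loc}(\mathcal Q_j)=J_j. \tag{9}$$
This is clear for $j=0$. By Lemma 2, applied with $j$ in place of $d$, raising the bound on $\deg x(s)$ adds free tail coordinates and does not change the left side. So we may assume $j=d$.

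*A smooth ambient space.* Let $\mathbb P$ be the quotient of the open subset of $\mathbb A\setminus O$ on which $\mathbb C^*$ acts freely. It contains $X$, with normal bundle $\mathcal N=(\bigoplus H^{w_i})/\widehat T$.

Consider curves $\Delta'\to\Delta$ obtained by attaching rational trees at interior points, with one marked smooth point over $0$. Equip $\Delta'$ with a line bundle $\mathcal L$ of nonnegative degree on each rational component, and trivialize the determinant of its derived direct image on $\Delta$. As in the construction of the map from graph spaces to quasimap spaces [Gi], there is a natural map $\mathcal L\to\mathcal O$. On $\Delta$ it vanishes at each attaching point, to the order given by the degree of the tree.

Sections of the $\mathcal L^{w_i}$ that define a stable map $u:\Delta'\to\mathbb P$ thus also define a disc in $\mathbb A$. Let $\widetilde W$ be the space of such data whose disc lies in $W$.

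The $\mathcal L^{w_i}$ have no higher cohomology. Moreover $q$ lifts to a section of $\mathcal L^\kappa$, so the corrections $tq^2y'$ of Lemma 2 lift to sections of the $\mathcal L^{w_i}$. The tail map is therefore again a submersion, and $\widetilde W$ is a finite-dimensional complex orbifold.

*The virtual class.* Let $\mathcal M\subset\widetilde W$ be the closed substack where $u$ factors through $X$. It is proper over $W$, by compactness for stable maps.

We have $H^1(u^*\mathcal N)=0$. So the sections $\xi$ of $u^*\mathcal N$ with $\deg df(\xi)\le3\delta$ form a vector bundle $\mathrm{Ob}$ on $\mathcal M$. The first-order normal displacement of $u$ embeds the normal cone of $\mathcal M\subset\widetilde W$ in $\mathrm{Ob}$. Intersect this cone with the zero section, and impose $F$ at the marked point. We obtain an equivariant virtual class of dimension $M_0$, supported over $\mathcal D$.

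On the locus without trees, this is the fundamental class of a dense open subset of $\mathcal Q_d$. Every tree is contracted by $\varphi$, so the locus with trees maps into $\{m\ge1\}$. By Lemma 4, that set has dimension less than $M_0$. The virtual class therefore pushes forward to $[\mathcal Q_d]$.

*Localization.* The proof of virtual localization in [GP] uses only a cone in a vector bundle over a closed substack of a smooth stack. It applies here in Borel–Moore homology.

At a fixed point, $u$ is constant on $\Delta$, and there is one tree, of degree $d$, over $0$. The tree carries the marked point and the node. So the fixed locus is $\bigsqcup_{H\cdot\beta=d}\overline M_{0,2}(X,\beta)$, together with the choice of $\Phi$ at the node. The weight zero part of $T\widetilde W\to\mathrm{Ob}$ is its usual obstruction theory, presented through $X\subset\mathbb P$.

The moving part has two terms. Smoothing the node contributes $-1-\psi_2$. Sections on $\Delta$ that vanish at the node contribute one copy of $\widehat T$ in each weight $1,\dots,d'$. This proves (9). ∎

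## 6. Proof of Proposition 1

In Lemma 3, the numerator has $(3N-1)\delta=c_0+d+(n+1)d'$ factors. We can therefore rewrite that lemma as
$$I_{d,b}=\Theta_{d,b}\cdot b^{c_0}\,\mathsf e_1\cdots\mathsf e_{d'}\cap\operatorname{loc}(\mathcal C_b), \tag{10}$$
where $\|\Theta_{d,b}\|\le C^d$, and $\Theta_{d,b}\to1$ as $b\to\infty$ for fixed $d$.

Use as coordinates transverse to the fixed locus the coefficients of $\eta$ and the coefficients of nonzero weight of $\bar s$ and $\sigma$. There are at most $Cd$ of them. After dividing by $\mathbf T$, they take values in line bundles from a fixed finite list. Each circle weight occurs at most $C$ times.

Specialize $\mathcal C_b^{(m)}$ by dilating these coordinates one at a time, beginning with those of $\eta$. The result is $\sum_SB_S\times\mathbb C^S$. Here $S$ runs over subsets of the coordinates, and $B_S$ is an effective cycle on $B$. It is algebraic by Lemma 2. If $a_j$ and $L_j$ are the weight and line bundle of the coordinate $j$, then
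$$\operatorname{loc}(\mathcal C_b^{(m)})=\sum_S\frac{[B_S]}{\prod_{j\in S}(a_j+c_1(L_j))}. \tag{11}$$

Suppose $B_S\ne0$, and let $S$ contain $c_0+k$ coordinates of $\eta$. Complete the coordinates in $S$ to a map $\pi$ to $\mathbb C^M$, using general polynomials of bounded degree in the fixed-locus coordinates $(p,\Phi)$. By conservation of number, there is an open set of fibres of $\pi$ on $\mathcal C_b^{(m)}$ with at least $\deg B_S$ points. The degree is taken in a fixed projective closure of $B$.

Exactly $M_0-k$ components of $\pi$ depend only on $w$, so Lemma 4 gives $m\le k$. Lemma 5 gives $\deg B_S\le C^dN_m$. The homology class of an effective cycle on a fixed projective variety is bounded by a constant times its degree, as one sees by integrating differential forms. Hence $\|[B_S]\|\le C^dN_m$.

The product of the weights of the $\eta$-coordinates in $S$ is at least $C^{-d}b^{c_0+k}$. The number of other coordinates in $S$ is
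$$n_S=(n+1)d'+d-k+O(1).$$
Their weights are nonzero integers of bounded multiplicity. So their product has modulus at least $(n_S/C)^{n_S}\ge C^{-d}d^{n_S}$. Finally, $\|\mathsf e_1\cdots\mathsf e_{d'}\|\le C^dd^{(n+1)d'}$.

The contribution of $S$ to (10) is therefore at most
$$(C/d)^d\,(d/b)^k\,N_m .$$
If $k=0$, then $m=0$ and this is $(C/d)^d$. If $k\ge1$, then $(d/b)^kN_m\le e^d/b$, because $m\le k$ and $d^g/g!\le e^d$. There are at most $C^d$ pairs $(m,S)$. This proves $\|I_{d,b}\|\le(C/d)^d$.

For fixed $d$, the terms with $k\ge1$ tend to zero. To evaluate those with $k=0$, stop the specialization after the $\eta$-coordinates. By the remark following Lemma 4, each component of $\mathcal D_0$ then occurs exactly once, multiplied by a coordinate subspace of dimension $c_0$. The weights of that subspace are $b+O(d)$. Hence
$$b^{c_0}\operatorname{loc}(\mathcal C_b)\longrightarrow\operatorname{loc}(\mathcal D_0).$$
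Equation (10) and Lemma 6 give $I_{d,b}\to I_d$. This proves Proposition 1, and with it Theorem C. ∎

## 7. Proofs of Theorems A and B

**Proof of Theorem B.** Choose a fibre $X_0$ of positive dimension and a component $F$ of maximal dimension. Since $Y$ is Kähler, every stable map whose class is killed by $\varphi_*$ lies in a fibre. We first check that Theorem C holds for $\mathcal Z_F$. If $\varphi$ is algebraic, it suffices to restrict to an affine neighbourhood of $\varphi(X_0)$.

In general, a neighbourhood of $X_0$ is a closed submanifold of $\mathbb P^L\times U$, where $U$ is a ball with coordinates $y$. It is defined by finitely many homogeneous polynomials with coefficients in $\mathbb C\{y\}$. Near each point of $X_0$, it is cut out by equations with independent differentials. Finitely many algebraic identities express this.

By Popescu's theorem, these data descend to a smooth $\mathbb C[y]$-algebra $\mathcal A$ mapping to $\mathbb C\{y\}$. We obtain a closed subscheme $\mathcal X\subset\mathbb P^L\times\operatorname{Spec}\mathcal A$ and an immersion germ $\iota:U\to\operatorname{Spec}\mathcal A$. Along $X_0$, the scheme $\mathcal X$ is smooth and meets $\mathbb P^L\times\iota(U)$ transversally in $X$.

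Local equations of $\iota(U)$ thus exhibit $X$, near $X_0$, as a fibre of a holomorphic submersion of $\mathcal X$. This submersion is constant on contracted curves. By locality and compatibility of virtual classes with families, $X$ and $\mathcal X$ have the same classes $J_d$. Their tangent bundles differ along $X_0$ by a trivial bundle. So they have the same series $\mathcal Z_F$.

After shrinking $\operatorname{Spec}\mathcal A$, the variety $\mathcal X$ is smooth and connected, and $-K_{\mathcal X}$ is ample. It is generically finite over its image, because $X$ is. Its Stein factorization therefore satisfies the hypotheses of Theorem C.

Now suppose that all three-point invariants in nonzero contracted classes vanish. The small quantum connection restricted to contracted classes is then classical, so its fundamental solution has no corrections. Hence
$$\mathcal Z_F(\tau)=\int_Fe^{\tau H}\widehat\Gamma_X=\frac{H^\nu\cdot F}{\nu!}\,\tau^\nu+\text{lower terms}.$$
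This is unbounded as $\tau\to-\infty$. But Theorem C gives $0\le\mathcal Z_F(\tau)\le\mathcal Z_F(0)$ for $\tau\le0$, a contradiction. ∎

**Proof of Theorem A.** If $K_X$ is nef, there are no stable maps of negative canonical degree, so the invariants vanish.

Suppose $K_X$ is not nef. Then there is a projective contraction $\varphi:X\to Y$ onto a normal Kähler space, which is not an isomorphism, with $-K_X$ relatively ample. For projective $X$, this is the classical contraction theorem. In general, scale a Kähler class $\omega$ so that $K_X+\omega$ is nef but not Kähler, and apply [HX].

If $\varphi$ is bimeromorphic, Theorem B gives a nonzero invariant in a contracted class. That class has negative canonical degree.

Otherwise the general fibre is a Fano manifold, so $X$ is uniruled. The theorem of Kollár and Ruan [K, R2] then gives a nonzero genus zero invariant in the class of a free rational curve. That class has canonical degree at most $-2$.

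Finally, a symplectic equivalence preserves both the canonical class and the Gromov–Witten invariants. It therefore preserves nefness of the canonical bundle. ∎
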